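\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}

\begin{document}

\title[Point vortices reaching infinity in finite time]{Point vortices reaching infinity in finite time for the Euler and generalized surface quasi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the point vortex system of the generalized surface quasi-geostrophic equation,
\[
\dot z_j=\sum_{k\ne j}m_k\frac{i(z_j-z_k)}{|z_j-z_k|^{4-2s}},\qquad 0<s\le 1,
\]
where $s=1$ is the Helmholtz--Kirchhoff system of the Euler equation. For every $s$ we construct a solution with six vortices, free of collisions on a bounded interval $[0,T)$, in which two vortices tend to infinity as $t\uparrow T$. This solves the vortex analogue of Painlev\'e's problem on non-collision singularities. With five vortices we obtain singular solutions that stay bounded and have no limit. We also find smooth Euler flows whose vorticity converges to a vortex pair travelling against Kirchhoff's law. The main ingredient is the nondegeneracy of the scattering of a tight travelling pair by a third vortex.
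\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{pv}
\dot z_j=\sum_{k\neq j}m_kK(z_j-z_k),\qquad K(z)=\frac{iz}{|z|^{4-2s}},\qquad j=1,\dots,N,
\end{equation}
for distinct points $z_j\in\mathbb C=\mathbb R^2$, nonzero real intensities $m_j$, and $0<s\le1$. Up to the unit of time, it is the law of motion of the vortices $\sum_j m_j\delta(x-z_j(t))$ for
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-s}\theta\qquad\text{in }\mathbb R^2,
\end{equation}
with $(a_1,a_2)^\perp=(a_2,-a_1)$. This is the Euler equation when $s=1$ and the surface quasi-geostrophic (SQG) equation when $s=\frac12$.

Much work has gone into finding regular solutions of \eqref{sqg} that follow a given solution of \eqref{pv}. See Marchioro and Pulvirenti \cite{MP93} for $s=1$, Rosenzweig \cite{Ros} for the generalized equation, and Ao, D\'avila, del Pino, Musso and Wei \cite{ADPMW} for travelling and rotating configurations. Such results apply only while the solution of \eqref{pv} exists. A basic question beneath the theory is therefore how that solution can cease to exist.

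One way is a \emph{collision}: all the positions converge as $t\uparrow T<\infty$, and some of the limits coincide. Self-similar collisions go back to Gr\"obli \cite{Gro}; see also \cite{Aref,NS} and, for $s<1$, \cite{BB}. If no subfamily of the intensities has zero sum, nothing else can happen. In that case solutions are bounded on bounded time intervals, by Marchioro and Pulvirenti \cite{MP94} and Godard-Cadillac \cite{GC}, and they are H\"older continuous up to the singular time, by Donati and Godard-Cadillac \cite{DGC}. The hypothesis excludes every system containing two opposite vortices. Without it, these works leave open whether the positions must converge, or even remain bounded.

For the Newtonian $N$-body problem this is the question of Painlev\'e \cite{Pai}. Von Zeipel \cite{vZ} showed that a singularity which is not a collision must be unbounded. After an example with regularized binary collisions by Mather and McGehee \cite{MM}, such singularities were constructed by Xia \cite{Xia}, Gerver \cite{Ger} and Xue \cite{Xue}. To our knowledge no example was known for \eqref{pv}. Our aim is to provide one for every $s$.

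\subsection{Main results}

\begin{theorem}\label{t1}
Let $0<s\le1$. There are nonzero intensities $m_1,\dots,m_6$, a time $T<\infty$, and a solution of \eqref{pv} on $[0,T)$ such that, as $t\uparrow T$,
\[
z_1,z_2\to0,\qquad |z_3|,|z_4|\to\infty,
\]
\[
\liminf|z_j|=0,\qquad \limsup|z_j|=\infty\qquad(j=5,6).
\]
For $s=1$ the intensities $(\sqrt{17},\sqrt{17},2,-2,4,-4)$ can be used. For $s<1$ one can use $(1,1,1,-1,a,-a)$ with any sufficiently small $a>0$.
\end{theorem}

In particular the non-neutrality hypothesis cannot be removed from \cite{MP94,GC,DGC}. The next result shows that von Zeipel's theorem has no counterpart for vortices.

\begin{theorem}\label{t2}
Let $0<s\le1$. There is a bounded solution of \eqref{pv} with five vortices, defined on a bounded interval $[0,T)$, in which two of the vortices have no limit as $t\uparrow T$.
\end{theorem}

We do not claim that six and five are the smallest possible numbers. Both theorems concern \eqref{pv}, and they do not assert that smooth solutions of \eqref{sqg} become singular.

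\subsection{An extension to the Euler equation}

Desingularization theorems such as \cite[Theorem 1.1]{ADPMW} produce solutions that converge weakly to a vortex pair moving with the speed given by \eqref{pv}. Our construction shows that weak convergence alone does not determine this speed, or even its sign.

\begin{theorem}\label{t3}
Let $s=1$ and $m,d>0$. Let $V_0=-m/(4\pi d)$ be Kirchhoff's speed for the vortices $\pm m$ placed at $\pm de_1$. For every $V>V_0$ there are smooth solutions $\theta_n$ of \eqref{sqg}, compactly supported in space and uniformly bounded in $L^1$, such that for all $t\ge0$
\[
\theta_n(\cdot,t)\rightharpoonup m\,\delta(x-de_1-Vte_2)-m\,\delta(x+de_1-Vte_2).
\]
\end{theorem}

\subsection{The travelling pair as a messenger}

Two opposite vortices at a small distance travel fast along a straight line. If suitably aimed at a third vortex, the pair turns through any prescribed angle and leaves again. It can therefore be made to bounce among slower vortices, like a billiard ball.

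A vortex responds to a push by moving at right angles to it. Hence a tight pair bouncing inside a wider pair drives the wider pair \emph{backwards}. Occasional trips to two distant vortices of equal sign remove impulse from the wide pair, which then shrinks and speeds up. The same trips draw the two equal vortices together, and this keeps the total energy constant.

A light messenger between two subsystems is the central idea of \cite{MM,Xia,Ger,Xue}. Prescribing a sequence of close encounters by successive aiming is also classical; see for instance \cite{BM}. The three-vortex problem is integrable \cite{Gro,Aref}, and for $s<1$ we use a limit of it resembling the ray equations in \cite{BMc}. What is new here is the backward propulsion and its coupling to a source of energy.

Section \ref{s2} sets up the equations. In Section \ref{s3} we prove that the scattering of a pair by one vortex is nondegenerate. Theorem \ref{t1} is proved in Section \ref{s4} from two propositions. These rest on the linear estimate of Section \ref{s5} and are proved in Section \ref{s6}. Section \ref{s7} contains the proofs of Theorems \ref{t2} and \ref{t3}.

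\section{The equations for a tight pair among four vortices}\label{s2}

Put $\alpha=2-2s\in[0,2)$ and $x\cdot y=\operatorname{Re}(x\bar y)$. Let $G(r)=r^{-\alpha}/\alpha$ if $\alpha>0$ and $G(r)=-\log r$ if $\alpha=0$. System \eqref{pv} conserves
\[
P=\sum m_jz_j,\qquad I=\sum m_j|z_j|^2,\qquad H=\sum_{j<k}m_jm_kG(|z_j-z_k|).
\]
It is invariant under translations, rotations, and dilations in which time scales like length to the power $2+\alpha$. We take the intensities $(\Gamma,\Gamma,\gamma,-\gamma,\kappa^{1+\alpha},-\kappa^{1+\alpha})$, where
\[
\Gamma=\tfrac{\sqrt{17}}4,\ \ \gamma=\tfrac12,\ \ \kappa=1\quad\text{if }\alpha=0,
\qquad
\Gamma=\gamma=1,\ \ \kappa\text{ small}\quad\text{if }\alpha>0.
\]
Multiplying all intensities by a positive constant only changes the unit of time.

We call $z_1,\dots,z_4$ the \emph{walls}. They form two pairs of \emph{partners}: the \emph{base} $z_1,z_2$ and the \emph{front} $z_3,z_4$. The pair $z_5,z_6$ is the \emph{shuttle}. Write
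\[
z_{5,6}=x\pm\tfrac\kappa2\xi,\qquad \rho=|\xi|,\qquad \nu=-i\xi/\rho,\qquad \vartheta=\arg\nu,\qquad \mu=\kappa^{2+\alpha}.
\]
With $u=\sum_{l\le4}m_lK(\cdot-z_l)$, the system reads
\begin{equation}\label{sys}
\begin{gathered}
\dot x=\rho^{-1-\alpha}\nu+\frac{u(z_5)+u(z_6)}2,\qquad \dot\xi=\frac{u(z_5)-u(z_6)}\kappa,\\
\dot z_l=\sum_{k\le4,\,k\ne l}m_kK(z_l-z_k)+v_l,\qquad v_l=\mu\,\frac{K(z_l-z_5)-K(z_l-z_6)}\kappa .
\end{gathered}
\end{equation}
The right sides and their derivatives extend continuously to $\kappa=0$. If $r=|x-z_l|\ge2\rho$, then $|v_l|\le C\mu\rho\, r^{-2-\alpha}$. For the base and the front we set
\[
\beta=z_1-z_2,\qquad b=|\beta|,\qquad c=\tfrac12(z_1+z_2),
\]
\[
\zeta=z_3-z_4,\qquad L=|\zeta|,\qquad X=\tfrac12(z_3+z_4),\qquad D=|X|,\qquad n=X/D.
\]
Then
\begin{equation}\label{PI}
P=2\Gamma c+\gamma\zeta+\mu\xi,\qquad I=2\Gamma|c|^2+\tfrac\Gamma2b^2+2\gamma\,\zeta\cdot X+2\mu\,\xi\cdot x.
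\end{equation}

The parameters are chosen in this order: a large $R$; a small $\eta$, depending on $R$; and, if $\alpha>0$, a small $\kappa$, depending on both. Constants $C$ and those in $O(\cdot)$ depend only on $s$. A constant $C_R$ may also depend on $R$. A state is \emph{regular} if
\begin{equation}\label{reg}
\rho\le\eta b,\qquad L+|c|\le\eta D,\qquad \Big|\frac{i\zeta}L-n\Big|\le\eta,\qquad
\frac{b^{2+\alpha}}{\eta\mu}\le D\rho^{1+\alpha}\le\eta L^{2+\alpha}.
\end{equation}
The last condition says that a trip from the front to the base lasts many rotations of the base, but is short on the time scale of the front. Everything below holds for all small $\eta$, so we may freely replace $\eta$ by $2\eta$ in \eqref{reg}.

Relative to a point $z$, the position of the shuttle has coordinates $(h,\lambda)$ defined by
\[
x-z=h\xi+\lambda\rho\nu .
\]
Thus $h$ is the impact parameter. Section \ref{s3} attaches to each intensity $m$ a compact interval $\cI_m$. A \emph{pencil at the wall $z_j$} is a $C^1$ arc of states with $\lambda=-R$ relative to $z_j$, parametrized by $h\in\cI_{m_j}$, along which
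\begin{equation}\label{pen}
|\partial_h\xi|+\sum_{l\le4}|\partial_hz_l|\le R^{-1/2}\rho .
\end{equation}
It is regular if all its states are. A pencil \emph{leads to} another if the flow carries a closed subarc of the first onto the second, without collisions and with a continuous transit time.

\section{The nondegeneracy of the scattering by one vortex}\label{s3}

In this section there is a single wall $z$, of intensity $m$. We assume $m\ne0,\pm1$ if $\alpha=0$, and $m=\pm1$ if $\alpha>0$.

\begin{proposition}\label{scat}
There are a compact interval $\cI_m$ and a constant $C$ such that the following holds for all large $R$ and, if $\alpha>0$, all $\kappa$ small depending on $R$.

A solution starting at $\lambda=-R$ with $h\in\cI_m$ crosses $\lambda=R$ transversally within time $C_R\rho^{2+\alpha}$. Meanwhile $|\xi|$, $|z_5-z|$ and $|z_6-z|$ stay between $\rho/C_R$ and $C_R\rho$. At the crossing, $z$ has moved by $-\mu\Delta\xi/m$, and $(\vartheta,\rho,h)$ has become $(\vartheta+\Theta(h),\rho\,a(h),\tilde h(h))$. The range of $\Theta$ has length at least $4\pi$, and
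\[
|\Theta'|\ge1/C,\qquad |\Theta'|+|a'|+|\tilde h|+|\tilde h'|\le C,\qquad |a-1|\le C/R .
\]
\end{proposition}

\begin{proof}
Conjugating the positions and reversing all signs preserves \eqref{pv}, so we assume $m>0$. Conservation of $P$ gives the displacement of $z$. Together with $I$, it shows that
\begin{equation}\label{J}
\rho^2\big(h-\mu/(2m)\big)\quad\text{is conserved.}
\end{equation}

\smallskip\noindent{\bf Step 1.} Reduction to complete scattering.
For $h$ bounded and $|\lambda|$ large we have $\rho^{2+\alpha}\dot\lambda=1+O(1/|\lambda|)$, so $\lambda$ can be taken as the independent variable. By invariance, \eqref{sys} and \eqref{J}, the derivatives of $\vartheta$, $\log\rho$ and $h$ are then functions of $(h,\lambda)$ alone. They are $O(\lambda^{-2})$, and so are their $h$-derivatives. Hence $\vartheta,\log\rho,h$ have limits at $\lambda=\pm\infty$, which differ from their values at $\pm R$ by $O(1/R)$ in $C^1$. By conservation of energy, $\rho$ has the same limit at both ends.

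It therefore suffices to find an interval of asymptotic impact parameters $h_0$ with two properties. The orbits must go from $\lambda=-\infty$ to $+\infty$ without collision, and the total deflection $\Theta_\infty(h_0)$ must be unbounded with nonvanishing derivative. We then take for $\cI_m$ a suitable compact subinterval. If $\alpha>0$ it suffices to treat $\kappa=0$, since for fixed $R$ the transition map depends continuously on $\kappa$ in $C^1$.

\smallskip\noindent{\bf Step 2.} The case $\alpha=0$.
Let $A=(h+\frac12)^2+\lambda^2$ and $B=(h-\frac12)^2+\lambda^2$. From \eqref{sys} and \eqref{J},
\[
\rho^2\dot h=(1-2mh)\,\lambda\Big(\frac1A-\frac1B\Big),\qquad
\rho^2\dot\vartheta=m\Big(\frac{h+\frac12}A-\frac{h-\frac12}B\Big).
\]
Conservation of energy says that $\rho^2(B/A)^m$ is constant. Since $A-B=2h$, the orbit lies on the curve
\[
\frac AB=q(h):=\Big(\frac{1-2mh_0}{1-2mh}\Big)^{1/m},\qquad
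\lambda^2=F(h):=\frac{2h}{q-1}-\Big(h-\frac12\Big)^2 .
\]

First let $h_0=0$ and $0<h<1/(2m)$. In terms of $w=1/q\in(0,1)$,
\[
A=\frac{1-w^m}{m(1-w)}=\int_0^1(1-t+tw)^{m-1}dt,\qquad B=wA.
\]
Thus $B'(w)>0$, while $A'(w)$ has the sign of $m-1$. As $w$ runs from $0$ to $1$, $(A,B)$ runs from $(1/m,0)$ to $(1,1)$. Heron's formula gives
\[
4F=\big((\sqrt A+\sqrt B)^2-1\big)\big(1-(\sqrt A-\sqrt B)^2\big).
\]
If $m>1$, the second factor is positive and the first has exactly one zero, which is simple. If $m<1$, the roles of the factors are exchanged. So $F$ starts from $F(0)=\frac34$ and reaches a simple zero.

Now let $h_0>0$ be small and $r=h-h_0$. Then $F=f_1+h_0f_2/r$, where
\[
f_2=\frac{2r}{q-1},\qquad f_1=f_2-\Big(h-\frac12\Big)^2
\]
are smooth in $(r,h_0)$ and equal $1$ and $\frac34$ at $(0,0)$. Hence $F>0$ up to a simple zero $r_*$ that depends smoothly on $h_0$, including at $h_0=0$. Along the orbit $r$ increases from $0$ to $r_*$ while $\lambda<0$, and then returns to $0$ with $\lambda>0$. Dividing $\dot\vartheta$ by $\dot h$, we find
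\[
\Theta_\infty=\int_0^{r_*}\frac{g\,dr}{\sqrt{r(rf_1+h_0f_2)}},\qquad
g=\frac{2m}{1-2mh}\Big(\frac{(q+1)f_2}4-hr\Big),\qquad g(0,0)=m .
\]
Split the integral at a small fixed $r_1$. The part over $[r_1,r_*]$ is $C^1$ up to $h_0=0$. The $h_0$-derivative of the other part is
\[
-\frac12\int_0^{r_1}\frac{gf_2\,dr}{r^{1/2}(rf_1+h_0f_2)^{3/2}}+O(|\log h_0|).
\]
So $\Theta_\infty'\le-1/(Ch_0)$ for small $h_0>0$, as required.

\smallskip\noindent{\bf Step 3.} The case $\alpha>0$, $\kappa=0$, $m=1$.
The wall is at rest, and $y=x-z$ satisfies $\dot y=K(y)-K(\xi)$, $\dot\xi=DK(y)\xi$. Normalize $\rho\to1$ at infinity. Take $h_0=-k<0$ and put $r=|y|$. The conservation laws are
\[
\xi\cdot y=-k,\qquad \rho^{-\alpha}=1+\alpha kr^{-2-\alpha}.
\]
Let $\chi=k/(\rho r)$ and $v=1-\rho^\alpha$. Then
\[
|\dot r|=\rho^{-1-\alpha}\sqrt{1-\chi^2},\qquad
\frac{d\log\chi}{d\log r}=-1-\frac{2+\alpha}\alpha v,\qquad
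\frac{d}{dt}\arg y=r^{-2-\alpha}+k\rho^{-2-\alpha}r^{-2}.
\]
Hence $\chi$ increases from $0$ to a simple turning point at $\chi=1$, and then returns to $0$. Using $\chi$ as the variable of integration,
\[
\Theta_\infty=-\pi+2\int_0^1\frac{v+\alpha\chi^2}{\alpha+(2+\alpha)v}\,\frac{d\chi}{\chi^2\sqrt{1-\chi^2}},\qquad
\frac{v}{(1-v)^{2+2/\alpha}}=\frac{\alpha\chi^{2+\alpha}}{k^{1+\alpha}} .
\]
The $v$-derivative of the first factor in the integral is
\[
\frac{\alpha\,(1-(2+\alpha)\chi^2)}{(\alpha+(2+\alpha)v)^2}.
\]
It is bounded, and it is at least $1/C$ for $\chi\le\frac12$. The quantity $-k\partial_kv$ lies between $0$ and $Cv$, and it is at least $1/C$ when $\chi\in[\epsilon,2\epsilon]$, where $\epsilon=k^{(1+\alpha)/(2+\alpha)}$. Therefore $-k\,\partial_k\Theta_\infty\ge1/(C\epsilon)-C$, which tends to infinity as $k\to0$.
\end{proof}

\section{Construction of the escaping solution: the proof of Theorem \ref{t1}}\label{s4}

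Two propositions, proved in Section \ref{s6}, describe the available moves. For a base wall, define the lever arm
\[
\sigma_k=\frac2b\,(z_k-c)\cdot(i\,n)\in[-1,1],\qquad \sigma_1=-\sigma_2 .
\]
Quantities without a time argument are evaluated at the start of the move.

\begin{proposition}\label{step}
Let $\cP$ be a regular pencil at $z_j$.
\begin{enumerate}
\item[(a)] $\cP$ leads to a pencil at the partner of $z_j$. If $z_j$ is in the base and $|\sigma_j|\ge0.9$ on $\cP$, it also leads to a pencil at either front wall.
\item[(b)] If $z_j$ is in the front and $\varsigma=\pm1$, then $\cP$ leads to a pencil at some base wall $z_k$ on which $\varsigma\sigma_k\ge-0.6$.
\end{enumerate}
Let $z_k$ be the target, $d=|z_k-z_j|$ and $\nu_*=(z_k-z_j)/d$. The transit lasts $d\rho^{1+\alpha}(1+O(1/R))$, and the shuttle stays within $2d$ of $z_j$. The transit consists of two parts.

The first is a \emph{scattering}, of duration at most $C_R\rho^{2+\alpha}$. It ends at $\lambda=R$, $|h|\le C$ relative to $z_j$, and over it
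\[
\int v_j\,dt=\frac{i\mu\rho}{m_j}(\nu-\nu_*)+O\Big(\frac{\mu\rho}R\Big),\qquad \int|v_j|\,dt\le C_R\mu\rho .
\]
The second is a \emph{flight}, during which $\xi=i\rho\nu_*+O(\rho/R)$. One has $\int|v_l|\,dt=O(\mu\rho/R)$ over the flight for every $l$, and over the scattering for $l\ne j$.
\end{proposition}

\begin{proposition}\label{visit}
Let $\cP$ be a regular pencil at a front wall $z_j$, and let $\varsigma=\pm1$. Through a visit to the base, $\cP$ leads to a pencil at either front wall. The transit lasts at most $3D\rho^{1+\alpha}$. It begins with a scattering as above, with $\nu_*=-n+O(\eta)$. Afterwards $\int(|v_3|+|v_4|)\,dt=O(\mu\rho/R)$. On arrival $\xi=i\rho n+O(\rho/R)$, and
\[
\tfrac14\mu\rho\le-\varsigma\,\Delta b\le3\mu\rho .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t1}]
Put $\eta_0=\eta/8$ if $\alpha=0$. If $\alpha>0$, put $\eta_0=\mu^{1/\alpha}$, with $\kappa$ so small that $\eta_0\le\eta/8$. A last parameter $L_0$ will be taken small. The positive constants $c_1,C_1$ may depend on everything except $L_0$. Define
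\[
\cL=\frac{|\gamma\zeta+\mu\xi|}\gamma=L+O(\rho),\qquad Q=D\sqrt{\cL},\qquad S=\frac{b}{\cL^{4}} .
\]
Call a state \emph{good} if $P=I=0$, $(i\zeta)\cdot n>0$, $|x|\le2D$, and
\[
|\log Q|\le\tfrac12,\qquad|\log S|\le\tfrac12,\qquad \cL\le2L_0,\qquad \tfrac12\eta_0\le\rho/b\le2\eta_0 .
\]
For a good state, \eqref{PI} gives $|c|=O(L)$ and $|\zeta\cdot n|/L=O(L/D+\rho/L)$. So good states are regular, with room to spare, when $L_0$ is small.

\smallskip\noindent{\bf Step 1.} The initial pencil.
Take $\zeta=-iL_0$, $b=L_0^4$, $\xi=\rho=\eta_0b$, and any orientation of the base. Then $\nu=\zeta/L$. Choose $c$ so that $P=0$. Place the shuttle at $\lambda=-R$, $h\in\cI_\gamma$ relative to $z_3$, and put $X=L_0^{-1/2}-iw$ with $w$ real. By \eqref{PI}, $I$ is affine in $(w,h)$, with slopes $2\gamma L_0$ and $2\mu\rho^2$. Solving $I=0$ gives $w=O(L_0)$ and $\partial_hw=O(\rho^2/L_0)$. This defines a pencil of good states at $z_3$, on which $Q$ and $S$ tend to $1$ as $L_0\to0$.

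\smallskip\noindent{\bf Step 2.} Two cycles.
Let $\cP$ be a pencil of good states at $z_3$ with $\nu=\zeta/L+O(1/R)$. We describe two cycles. Each ends with a step from $z_4$ to $z_3$, so the relation $\nu=\zeta/L+O(1/R)$ is restored. We write $\tau$ for the duration of a cycle. From \eqref{sys},
\begin{equation}\label{front}
\begin{aligned}
\dot X&=-\gamma L^{-2-\alpha}\,i\zeta+\tfrac12(v_3+v_4)+O(D^{-1-\alpha}),\\
\gamma\dot\zeta&=m_3v_3+m_4v_4+O(LD^{-2-\alpha}).
\end{aligned}
\end{equation}
While the shuttle is within $3L$ of $X$, the logarithmic derivatives of $b$ and of $\gamma\zeta+\mu\xi$ are $O(D^{-2})$. For the latter, this is because it is the impulse of the neutral group $z_3,\dots,z_6$.

A \emph{run} is the itinerary $z_3\to z_4\to z_3$. Here $\tau=2L\rho^{1+\alpha}(1+O(1/R))$. By Proposition \ref{step}, both $\int v_3$ and $\int v_4$ equal $2\mu\rho\,n/\gamma+O(\mu\rho/R)$. Hence \eqref{front} gives
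\[
\Delta D=\frac{2\mu\rho}\gamma\Big(1-\frac{\gamma^2}\mu\Big(\frac\rho L\Big)^\alpha+O\Big(\frac1R\Big)\Big).
\]
The middle term is $\frac14$ if $\alpha=0$, and it tends to zero with $L_0$ if $\alpha>0$. Thus
\begin{equation}\label{run}
\mu\rho\le\Delta D\le5\mu\rho,\qquad |\Delta\log\cL|+|\Delta\log b|\le C\tau D^{-2},\qquad \tau\le3L\rho .
\end{equation}

A \emph{push of sign $\varsigma$} is a visit to the base as in Proposition \ref{visit}, from $z_3$ to $z_4$, followed by the step $z_4\to z_3$. During the visit, $\gamma\zeta$ changes by $i\mu\rho(\nu+n)$ and $\mu\xi$ by $i\mu\rho(n-\nu)$, up to $O(\mu\rho/R)$. The total change is $2i\mu\rho n+O(\mu\rho/R)$, while $\zeta=-iLn+O(\eta L)$. Also, the first term of $\dot X$ in \eqref{front} points towards the origin. We obtain
\begin{equation}\label{push}
\begin{gathered}
\mu\rho\le-\Delta\cL\le5\mu\rho,\qquad \tfrac15\mu\rho\le-\varsigma\Delta b\le4\mu\rho,\\
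-C_1\rho D/L\le\Delta D\le C_1\rho,\qquad \tau\le4D\rho .
\end{gathered}
\end{equation}

\smallskip\noindent{\bf Step 3.} The rule.
Pick any state of the current pencil. If $Q<1$ there, perform a run. Otherwise perform a push, with $\varsigma=1$ if $S\ge1$ and $\varsigma=-1$ if $S<1$. Let
\[
\Phi=M\sqrt{\cL}+1/D,
\]
where $M\ge10$ is a large constant independent of $L_0$. We claim that at the end of every cycle, along every solution that is still retained, the state is good and
\begin{equation}\label{ind}
|\log Q|\le\tfrac14,\qquad|\log S|\le\tfrac14+t,\qquad\Phi+c_1t\le\Phi(0),
\end{equation}
where $t$ is the elapsed time. We argue by induction.

By \eqref{pen}, $\log Q$ and $\log S$ vary by $O(\eta)$ over a pencil. By \eqref{run} and \eqref{push}, a cycle changes them by $O(\eta)$. A run increases $Q$, because $\rho/D\gg\rho L/D^2$. A push decreases $Q$, because $\rho/L\gg\rho/D$. A push changes $\log S$ with the sign of $-\varsigma$, because $b\ll L$. A run changes $\log S$ by less than $\tau$. The first two bounds in \eqref{ind} follow.

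For the third, recall that $D$ is comparable to $L^{-1/2}$. In a push,
\[
\Delta\sqrt{\cL}\le-c_1\rho/\sqrt L,\qquad \Delta(1/D)\le C_1\rho/\sqrt L,\qquad \tau\le C_1\rho/\sqrt L .
\]
In a run,
\[
\Delta(1/D)\le-c_1\rho L,\qquad \Delta\sqrt{\cL}\le C_1\rho L^{5/2},\qquad \tau\le3\rho L .
\]
Taking $M$ large and then $L_0$ small gives $\Delta\Phi\le-c_1\tau$ in both cases. This proves \eqref{ind}. In particular $t\le C_1\sqrt{L_0}\le\frac14$ and $\cL\le2L_0$.

The direction of $\zeta$ changes little in a cycle and stays almost orthogonal to $n$, so $(i\zeta)\cdot n>0$ persists. It remains to control $\rho/b$, for which we use the energy. On a pencil, the interaction energy of the shuttle with the walls is $O(\mu\rho^{-\alpha}/R)$. If $\alpha=0$, then
\[
H=-\tfrac{17}{16}\log b+\tfrac14\log L+\log\rho+O(1/R),
\]
and so $\rho/b=\eta_0S^{1/16}(1+O(1/R))$. If $\alpha>0$, then
\[
\alpha H=b^{-\alpha}-\mu\rho^{-\alpha}(1+O(1/R))+O(L^{-\alpha}).
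\]
The initial data give $|H|\le Cb(0)^{-\alpha}/R$, and $b\le Cb(0)$. Hence $\rho/b=\eta_0(1+O(1/R))$. In both cases the new states are good, and the claim is proved.

\smallskip\noindent{\bf Step 4.} Conclusion.
The cycles select a decreasing sequence of nonempty compact subarcs of the initial pencil. A point of their intersection gives a collision-free solution performing all the cycles. By \eqref{ind}, their total duration $T$ is finite.

Suppose that $\Phi$ had a positive limit. Then $L$, $b$ and $\rho$ would be bounded below. Each cycle lasts at least $L\rho^{1+\alpha}$, so $T$ would be infinite. Therefore $\Phi\to0$, which gives $\cL,b,|c|\to0$ and $D\to\infty$. These quantities change by bounded factors within a cycle, so $z_1,z_2\to0$ and $|z_3|,|z_4|\to\infty$ as $t\uparrow T$.

By \eqref{run}, the runs alone change $\log\cL$ by a bounded amount. Hence there are infinitely many pushes, and the shuttle visits both the base and the front at times arbitrarily close to $T$.
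\end{proof}

\section{Linear theory}\label{s5}

We now study a flight. We use units in which $\rho=1+O(1/R)$ at its start, and we may assume $\eta\le R^{-3}$.

Consider a solution issued from a regular state, on a time interval of length at most $CD$. Suppose that the shuttle is at distance at least $\ell(t)/C$ from every wall, where $\ell\ge R$ and $\int\ell^{-2}dt\le C/R$. Then \eqref{sys}, \eqref{reg} and a continuity argument give
\begin{equation}\label{c0}
\begin{gathered}
\dot\xi=O(\ell^{-2}),\qquad \xi=\xi(0)+O(1/R),\qquad \dot x=\nu(0)+O(1/R),\\
\dot z_l=O(R^{-2}),\qquad \int|v_l|\,dt=O(\mu/R).
\end{gathered}
\end{equation}
Moreover $b$, $\zeta$ and $X$ change only by relative amounts $O(1/R)$.

Let $\delta$ denote differentiation along a $C^1$ family of solutions, and assume that at $t=0$
\begin{equation}\label{data}
\delta\xi=i\xi+p\,\xi\ \text{ with $p$ real and }|p|\le C,\qquad |\delta x|\le CR,\qquad |\delta z_l|\le C .
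\end{equation}

\begin{lemma}\label{lin}
Let $z$ be a wall or the point $c$. Suppose that a solution of the family reaches $\lambda=-\Lambda$, $|h|\le\Lambda$ relative to $z$ at a time $T\le CD$, where $R\le\Lambda\le T/R$. Suppose that the distance condition above holds on $[0,T]$ with $\ell=\min(R+t,\Lambda+T-t)$. Then the crossing of $\lambda=-\Lambda$ is transversal, and the point of crossing satisfies
\[
\delta h=T(1+O(1/R)),\qquad |\delta\xi|+\sum_l|\delta z_l|\le CT/R .
\]
\end{lemma}

\begin{proof}
We first estimate variations at fixed time. Put
\[
\omega=R+t,\qquad Y=1+\sup_{[0,T]}\frac{|\delta x|+\sum_l|\delta z_l|}\omega,\qquad W(t)=\frac1R+\int_0^t\omega\ell^{-3}dt' .
\]
For $t'\le t$ we have $(t-t')\,\omega(t')\le\omega(t)\,\ell(t')$. Using this for the second bound below,
\begin{equation}\label{W}
W\le\frac{C\omega}{R^2},\qquad \int_0^tW\,dt'\le\frac{C\omega}R,\qquad \Lambda\big(1+W(T)\big)\le\frac{CT}R .
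\end{equation}

The linearization of \eqref{sys} gives $|\delta\dot\xi|+\sum_l|\delta v_l|\le C\ell^{-2}|\delta\xi|+C\ell^{-3}Y\omega$. By Gronwall's inequality,
\[
|\delta\xi-\delta\xi(0)|+\sum_l\int_0^t|\delta v_l|\,dt'\le CYW .
\]
The variation of $\rho^{-1-\alpha}\nu$ at $t=0$ is $i\nu+O(1/R)$ plus a bounded real multiple of $\nu$. The variation of the term containing $u$ in $\dot x$ is $O(\ell^{-2}Y\omega)$. With \eqref{c0} and \eqref{W} we obtain
\begin{equation}\label{dx}
\delta x=\delta x(0)+t\,(i+p')\,\nu(0)+O(Y\omega/R),\qquad p'\text{ real},\quad|p'|\le C.
\end{equation}

Next we estimate the walls. For $z_3$, $z_4$ and $c$, the interactions between walls contribute at most
\[
CT(L^{-2-\alpha}+D^{-2})\,Y\omega\le C\eta Y\omega,
\]
by \eqref{reg}. So the variations of these three points are $O(Y\omega/R)$.

The base may rotate many times during the flight, so for $\beta$ we use polar coordinates $(b,\phi)$. Let $f$ be the difference of the velocities induced at $z_1$ and $z_2$ by the other four vortices. Then
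\begin{equation}\label{polar}
\dot b=\frac{\beta\cdot f}b,\qquad \dot\phi=2\Gamma b^{-2-\alpha}+\frac{(i\beta)\cdot f}{b^2}.
\end{equation}
We have $|f|\le Cb(\ell^{-3}+D^{-2})$. This follows from the mean value theorem when $\ell\gg b$, and from $|v_l|\le C\ell^{-2}$ otherwise. Hence
\[
\int_0^t\Big(|\delta f|+\frac{|f|\,|\delta\beta|}b\Big)dt'\le CY(1+W).
\]
The first equation in \eqref{polar} gives $|\delta b|\le CY(1+W)$. The second then gives
\[
b|\delta\phi|\le CY(1+W)+Cb^{-2}Y\int_0^t(1+W)\,dt'\le CY\omega/R .
\]
Thus $|\delta z_l|\le CY\omega/R$ for all four walls. With \eqref{dx} this yields $Y\le C+CY/R$, and so $Y\le C$.

At time $T$ we differentiate $h=\xi\cdot(x-z)/\rho^2$. By \eqref{dx}, $\xi\cdot\delta x=T(1+O(1/R))$. The other terms are $O(T/R)$, by the last bound in \eqref{W}. Similarly $\delta\lambda=O(T)$. At the crossing $\dot\lambda=1+O(1/R)$, while $\dot h$, $\dot\xi$ and $\dot z_l$ are $O(1/R)$. Returning to the section therefore takes a time shift $O(T)$, which changes the variations of $h$, $\xi$ and $z_l$ by $O(T/R)$.
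\end{proof}

\section{Proof of Propositions \ref{step} and \ref{visit}}\label{s6}

We use units in which $\rho=1$ at one state of $\cP$.

\begin{proof}[Proof of Proposition \ref{step}]
We have $d\ge1/\eta$. In case (b), the target is for the moment the point $c$.

\smallskip\noindent{\bf Step 1.} The scattering.
Near $z_j$, the other walls induce a velocity $O(\eta)$ whose derivatives are $O(\eta^2)$. All walls move with speed $O(\eta)$, apart from $v_j$. Over a time $C_R$, the passage from $\lambda=-R$ to $\lambda=R$ is therefore $C_R\eta$-close in $C^1$ to that of Proposition \ref{scat}.

By \eqref{pen}, the exit angle $\vartheta$ satisfies $|\partial_h\vartheta|\ge1/C$ and ranges over an interval longer than $3\pi$. Use it as the parameter. Since $x=z_j+h\xi+R\rho\nu$ at the exit, \eqref{data} holds. We keep an arc on which $\vartheta-\arg\nu_*$ runs over $[-\frac1{10},\frac1{10}]$ modulo $2\pi$.

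\smallskip\noindent{\bf Step 2.} The first half of the flight.
Follow this arc for a time $d/2$. If the partner of $z_j$ is not the target, it is seen from $z_j$ at an angle at least $\pi/4$ from $\nu_*$. This follows from \eqref{reg} for a front wall, and from $|\sigma_j|\ge0.9$ for a base wall. By \eqref{c0} and continuity, the shuttle stays at distance at least $(R+t)/C$ from all walls. At time $d/2$, relative to the target, $|\lambda|$ is comparable to $d$ and the ratio $h/|\lambda|$ takes values below $-\frac1{10}$ and above $\frac1{10}$.

\smallskip\noindent{\bf Step 3.} The second half.
Consider the funnel
\[
\lambda\le-\Lambda,\qquad |h|\le\epsilon|\lambda|,\qquad\text{with }\epsilon=\tfrac1{100}.
\]
Choose a subarc inside it whose endpoints lie on the two lateral sides. In case (a), take $\Lambda=R$. The partner of the target is then either $z_j$, or a front wall lying almost at right angles to the path. So within the funnel all walls are at distance at least $|\lambda|/C$ from the shuttle. By \eqref{c0},
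\[
\dot\lambda=1+O(1/R),\qquad \dot h=O(1/R).
\]
Every solution therefore leaves the funnel transversally, and the exit point depends continuously on the parameter. The two endpoints leave through opposite sides. By connectedness, the solutions of some subarc leave through the bottom $\lambda=-R$ and cover it.

Lemma \ref{lin} applies to these solutions, with $T$ comparable to $d$. It shows that $h$ is a $C^1$ parameter on the image, and that
\[
|\partial_h\xi|+\sum_l|\partial_hz_l|\le C/R .
\]
The bottom contains $\cI_{m_k}$ and $R$ is large. Restricting to $h\in\cI_{m_k}$ gives a pencil.

In case (b), first take $\Lambda=200b$, with $b$ evaluated at one state of $\cP$. Both base walls are at distance at least $|\lambda|/2$ from the shuttle in this funnel. The same argument gives an arc on the bottom, where $h$ covers $[-2b,2b]$. By Lemma \ref{lin}, $z_1$ and $z_2$ vary by $O(b/R)$ along this arc. So $\sigma_1$ varies by $O(1/R)$.

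Now choose the wall, using any state of the arc. If $|\sigma_1|\ge\frac12$, take the wall $z_k$ with $\varsigma\sigma_k\ge\frac12$. Otherwise take the wall nearer to the front. In both cases the partner of $z_k$ is seen from $z_k$ at an angle at least $\pi/8$ from $n$. The remaining flight lasts $O(b)$, during which the base turns by $O(\eta)$. Repeat the funnel argument relative to $z_k$, with $\epsilon=\frac1{200}$ and $\Lambda=R$, and apply Lemma \ref{lin} to the whole flight. This gives a pencil at $z_k$ with $\varsigma\sigma_k\ge-0.6$.

\smallskip\noindent{\bf Step 4.} The estimates.
The flight starts within $CR$ of $z_j$ and ends within $CR$ of $z_k$, which has moved by $O(d/R^2)$. With \eqref{c0}, this gives the duration, the value of $\xi$, and the bound for $v_l$ over the flight. During the scattering, $v_l=O(\mu\eta^2)$ for $l\neq j$, and $|v_j|\le C_R\mu$. Moreover $m_jv_j+\mu\dot\xi=O(\mu\eta^2)$, because the contribution of $z_j$ to $\mu\dot\xi$ is exactly $-m_jv_j$. Integrating gives the formula for $\int v_j$.
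\end{proof}

\begin{proof}[Proof of Proposition \ref{visit}]
Apply Proposition \ref{step}(b) to reach the base. Then let the shuttle bounce between $z_1$ and $z_2$, using (a). Stop at the first pencil at $z_1$ that contains a state with $\varsigma\sigma_1\ge0.95$. From there return to the front, using (a) again. We must check that the states remain regular and that the bouncing ends.

Let $H'$ be the energy of the four vortices $z_1,z_2,z_5,z_6$ alone. Let $I'$ be their moment $\sum m_l|z_l-c'|^2$ about their center of vorticity $c'$. While the shuttle is at the base, the front acts on them through a field of gradient $O(D^{-2-\alpha})$. Hence
\[
|\dot H'|\le C_RD^{-2-\alpha},\qquad |\dot I'|\le Cb^2D^{-2-\alpha}.
\]
By \eqref{reg}, over a time $Cb^{2+\alpha}$ these quantities change by at most $C_R\eta\mu$. On the sections $|\lambda|=R$, $|h|\le C$ relative to a base wall $z_l$,
\begin{equation}\label{HI}
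I'=\tfrac\Gamma2b^2+2\mu\,\xi\cdot(z_l-c)+O(\mu),\qquad H'=\Gamma^2G(b)-\mu G(\rho)+O(\mu/R).
\end{equation}
The first identity shows that $b$ changes by $O(\mu)$. The second then gives $\rho=1+O(1/R)$. The front is governed by \eqref{front}, with $v_3,v_4=O(\mu D^{-2})$, and $c$ is determined by $P$. So \eqref{reg} persists, with $2\eta$ in place of $\eta$.

Consider a bounce other than the first, say at $z_1$. It has $\nu=\beta/b+O(1/R)$ and $\nu_*=-\beta/b$, so it moves $z_1$ by $2i\mu\beta/(\Gamma b)+O(\mu/R)$. By \eqref{polar}, this turns the base in the same sense as its own rotation. The same is true at $z_2$. Thus each such step increases $\phi$ by at least $b^{-1-\alpha}$ and at most $C\eta$, and it lasts at most $2b$. By \eqref{pen}, $\phi$ varies by $O(\eta)$ over a pencil. The stopping condition is therefore met before the base has turned by $3\pi$, which takes a time at most $Cb^{2+\alpha}\le C\eta D$.

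The duration of the visit, the final value of $\xi$, and the bound on $v_3,v_4$ now follow from Proposition \ref{step}. The two long flights change $b$ by $O(\mu/R+b/D)=O(\mu/R)$. On arrival at the base $\xi=-i\,n+O(1/R)$, and on departure $\xi=i\,n+O(1/R)$. Let $\sigma_{\rm in}$ and $\sigma_{\rm out}$ be the lever arms of the first and last walls used. The first identity in \eqref{HI} gives
\[
\Gamma\,\Delta b=-\mu\big(\sigma_{\rm in}+\sigma_{\rm out}+O(1/R)\big).
\]
Since $\varsigma\sigma_{\rm in}\ge-0.6$, $\varsigma\sigma_{\rm out}\ge0.9$ and $1\le\Gamma<1.1$, the bound on $\Delta b$ follows.
\end{proof}

\section{Proof of Theorems \ref{t2} and \ref{t3}}\label{s7}

Removing walls only removes terms from the estimates of Sections \ref{s5} and \ref{s6}. We use this twice.

\begin{proof}[Proof of Theorem \ref{t2}]
Remove $z_4$, put $X=z_3$, and drop the conditions on $L$ and $\zeta$ from \eqref{reg}. Start from a pencil at $z_3=1$, with $c=0$, $b=b_0$ small, and $\rho=\eta_0b_0$. Apply Proposition \ref{visit} repeatedly with $\varsigma=1$. As long as $D$ stays near $1$, conservation of energy gives
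\[
\frac\rho b=\eta_0\big(1+O(1/R)\big)\quad(\alpha>0),\qquad
\frac\rho b=\eta_0\Big(\frac b{b_0}\Big)^{1/16}\big(1+O(1/R)\big)\quad(\alpha=0).
\]
Hence \eqref{reg} holds at every stage if $b_0$ is small.

Each visit decreases $b$ by at least $\mu\rho/4$. It lasts at most $4\rho$, and it moves $z_3$ and $c$ by at most $C_1\rho$. The sum of $\rho$ over all visits is at most $4b_0/\mu$. So the total time $T$ and the total displacements of $z_3$ and $c$ are at most $C_1b_0$, and the process continues indefinitely. A point in the intersection of the nested arcs gives a bounded solution on $[0,T)$. Its shuttle passes near $0$ and near $1$ at times arbitrarily close to $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\alpha=0$, remove the base, and take any $\gamma>0$ with $\gamma\ne1$. Constants may now depend on $\gamma$, and regularity just means $\rho\le\eta L$. Start with $\zeta=2d$ and $X=0$, and perform only runs.

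Both $\gamma\zeta+\xi$ and the energy are conserved. On pencils the energy is $\log\rho+\gamma^2\log L+O(1/R)$. So $\rho$ stays comparable to its initial value $\rho_0$, and $\zeta=2d+O(C_R\rho_0)$ at all times. As in the derivation of \eqref{run}, the mean velocity of $X$ over each run is
\[
\frac{1-\gamma^2}{2d\gamma}\,i+O(1/R).
\]
Let $\rho_0\to0$ and then $R\to\infty$. The walls converge, locally uniformly in time, to a pair translating with this velocity. The shuttle is neutral and its size tends to zero, so it tends weakly to zero.

Multiply all intensities by $m/\gamma$ and restore the factor $1/(2\pi)$ of the Biot--Savart law. The limiting velocity becomes $Ve_2$, where
\[
V=\frac{m(\gamma^{-2}-1)}{4\pi d}.
\]
This takes every value above $V_0$ except $0$. The value $0$ is obtained by a diagonal sequence with $\gamma\to1$.

Finally we use the theorem of Marchioro and Pulvirenti \cite{MP93}. Given a collision-free solution of Kirchhoff's system on a compact time interval, replace the initial vortices by smooth one-signed blobs with the same circulations, of radius $\varepsilon$ and height $O(\varepsilon^{-2})$. As $\varepsilon\to0$, the corresponding Euler solutions converge weakly to the point vortex solution on that interval. We apply this on $[0,n]$ to the $n$-th solution above, with $\varepsilon$ sufficiently small. The resulting $\theta_n$ have $L^1$ norm $2m(1+1/\gamma)$ and the stated limit.
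\end{proof}

\end{document}
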